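\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mean}{Mean}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}

\title{Sharp approximation thresholds for power means of homogeneous scores\\
and for the matrix cube problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A unit vector is passed through several linear maps, each image receives a
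score that is homogeneous of degree two, and the scores are combined by a
power mean of order $p\le1$. We show that Gaussian rounding is optimal for
every fixed continuous semialgebraic score: it achieves a factor given by one
formula, and every larger constant is NP-hard. The theorem extends to matrix
variables and contains the known thresholds for common-subspace volumes. At
$p=1$ it determines the approximability of robust linear matrix inequalities
with independent uncertainty blocks. In particular, the Ben-Tal--Nemirovski
factor $\vartheta(d)\sim\sqrt{\pi d}/2$ for the matrix cube problem of rank
$d$ is optimal for every $d$ unless $\mathrm P=\mathrm{NP}$, and without a
rank bound every constant factor is NP-hard. The main tool is a
block-subspace hardness theorem that controls vectors with arbitrarily
concentrated energy. We also prove that computing the Martin mean of three
subspaces is NP-hard, which answers a question of Peregudin.

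\medskip\noindent\textbf{Keywords:} Hardness of approximation, Gaussian
rounding, robust semidefinite programming, matrix cube problem, Grassmannian
optimization.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many nonconvex problems are approximated by the same two steps. One optimizes
over a covariance matrix in place of a vector, and then samples a Gaussian
vector with that covariance. The loss is a Gaussian moment. The question is
whether this moment is a feature of the method or of the problem.

Fix a nonnegative function $\varphi$ on $d\times k$ matrices that is
homogeneous of degree two. Given matrices $L_1,\ldots,L_m$, we consider
\[
 \text{maximize}\quad\Mean_p\bigl[\varphi(L_iP)\bigr],
 \qquad\|P\|_{\rm F}^2=k .
\]
The choice $\varphi(Z)=\det(Z^*Z)^{1/k}$ is the common-subspace volume
problem. For that score, Peregudin \cite{Per} proved that Gaussian rounding is
optimal at every $p\le1$. His classification has one easy point,
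$(k,p)=(1,1)$, where the score is a quadratic form and the optimum is an
eigenvalue.

For other scores, this point is a basic problem of robust optimization. Given
self-adjoint matrices $B_i$, the \emph{matrix cube problem} asks for the
largest $R$ such that
\begin{equation}\label{eq:cube}
 I+\sum_{i=1}^m u_iB_i\succeq0\qquad\text{whenever }\max_i|u_i|\le R .
\end{equation}
The answer is the reciprocal of $\max_{\|x\|=1}\sum_i|x^*B_ix|$. Thus it is
the volume problem at $(k,p)=(1,1)$ with indefinite observations. Ben-Tal and
Nemirovski \cite{BN} approximated it within a factor $\vartheta(d)$ that
depends only on the largest rank $d$ of the $B_i$. Helton, Klep, McCullough
and Schweighofer \cite{HKMS} showed that $\vartheta(d)$ is the exact loss of
that particular relaxation. This leaves open whether another efficient method
can do better.

Our main theorem gives the optimal factor for all scores at once. It is the
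worst ratio between the Gaussian mean of $\varphi$ and the best mean available
to any distribution with the same covariance. For $k\ge2$ we impose one
concavity condition, which volume scores satisfy. It follows that
$\vartheta(d)$ cannot be improved in polynomial time, for any $d$ and over
either field, unless $\mathrm P=\mathrm{NP}$.

The difficulty lies at $p=1$. Earlier reductions produce a subspace in which
every vector is spread out inside \emph{most} of its coordinate blocks. At
$p=1$, a vector loses nothing by putting all its energy on the few remaining
blocks. We construct a subspace in which every vector is spread out inside the
blocks that \emph{carry its energy}. The construction needs only the PCP
theorem, a tensor power, an entropy inequality and a polynomial filter.

We also settle the question left open in \cite{Per} about the number of
observations. The Martin mean of two subspaces has a closed form. For three
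subspaces we show that computing it is NP-hard.

\subsection{Relation to earlier work}\label{sec:related}

\paragraph{Robust linear matrix inequalities.}
Exact NP-hardness of \eqref{eq:cube} goes back to Nemirovskii \cite{Nem}. The
matrix cube theorem \cite{BN} was extended to complex and block-structured
uncertainty in \cite{BNR}; see \cite{BEN} for its applications and \cite{KTT}
for general spectrahedral containment. The strongest earlier
inapproximability factor that we know, at any rank, is $\pi/2$. It follows
from the hardness of the $2\to1$ norm \cite{BRS}, because
$\|Ax\|_1\|Ay\|_1$ is a sum of absolute values of quadratic forms of rank two
in $(x,y)$. Our contribution is the matching lower bound at every rank. The
upper bounds for this problem are those of \cite{BN,BNR}.

\paragraph{Sharp Gaussian thresholds.}
The rounding argument used here is standard \cite{Nes,BN,Bar,Per}. Guruswami,
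Raghavendra, Saket and Wu \cite{GRSW} obtained sharp NP-hardness from smooth
Label Cover by encoding the constraints in a subspace. Bri\"et, Regev and
Saket \cite{BRS} developed this into the block-subspace promise later used in
\cite{BGGLT,ENO,Per}. We follow these papers in composing such a promise with
a central limit test, and Lemma~\ref{lem:clt} adapts the compactness argument
of \cite{Per}. For $p<1$ the earlier promise would be enough. For $p=1$,
Peregudin takes tensor powers of the subspace and uses the multilinearity of
the determinant in independently sampled rows. We also take tensor powers, but
prove a property of the subspace itself, which then applies to every score.

\paragraph{General optimality theorems and amplification.}
Our statement is modeled on Raghavendra's theorem for constraint satisfaction
\cite{Rag}, where local distributions are also coupled through their second
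moments. That theorem rests on Unique Games hardness, a proof of which has
recently been announced \cite{UG}. It concerns bounded variables, for which
energy cannot concentrate, and we use neither result. Tensor amplification of
norm gaps appears in \cite{BGGLT}. Dinur and Steurer \cite{DS} use expansion
to control nonuniform nonnegative assignments in products of games. Our
projectors have entries of both signs. The use of a low-degree polynomial in a
local operator to exploit its limited reach is borrowed from Hamiltonian
complexity; see Eldar and Harrow \cite{EH}.

\paragraph{Organization.}
Section~\ref{sec:form} defines scores, and Section~\ref{sec:main} states the
thresholds. Section~\ref{sec:round} treats rounding. Section~\ref{sec:hard}
proves the new subspace theorem. Section~\ref{sec:robust} applies it to robust
matrix inequalities, and Section~\ref{sec:martin} concerns three subspaces.
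The remaining proofs are in Appendices~\ref{app:alg}--\ref{app:martin}.

\section{Notation and problem formulation}\label{sec:form}

\subsection{Notation}
We work over $\F=\R$ or $\F=\C$, and $A^*$ is the adjoint. The symbol
$\|\cdot\|$ denotes the Euclidean norm of a vector and the Frobenius norm of a
matrix. For matrices, $\|\cdot\|_{\rm op}$ is the operator norm and
$\|\cdot\|_1$ is the trace norm. Standard Gaussian matrices have independent
centered entries of variance one, which are circularly symmetric over $\C$.
Logarithms and the Shannon entropy $\Ent$ use base $e$.

For a nonnegative integrable random variable $Y$ and $p\le1$, put
$\Mean_p[Y]\coloneqq(\E Y^p)^{1/p}$ if $p\ne0$ and
$\Mean_0[Y]\coloneqq\exp\E\log Y$. A divergent expectation gives the value
zero. For a finite list we use the uniform distribution. The functional
$\Mean_p$ is concave and increasing, and $\Mean_p[Y]\le\E Y$.

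\subsection{Scores and their means}
A \emph{score} is a continuous function $\varphi:\F^{d\times k}\to[0,\infty)$,
not identically zero, with two properties.
\begin{enumerate}
\item[(S1)] $\varphi(tZU)=t^2\varphi(Z)$ for all $t\ge0$ and all orthogonal or
unitary $U\in\F^{k\times k}$.
\item[(S2)] For each $Z$, the function $C\mapsto\varphi(ZC^{1/2})$ is concave
on $C\succeq0$.
\end{enumerate}
For $k=1$, condition (S2) follows from (S1). Given
$L_1,\ldots,L_m\in\F^{d\times n}$, define
\begin{equation}\label{eq:problem}
 F(P)\coloneqq\Mean_p\bigl[\varphi(L_iP)\bigr],\qquad
 \OPT\coloneqq\max\{F(P):P\in\F^{n\times k},\ \|P\|^2=k\}.
\end{equation}

For example, let $J$ be self-adjoint of rank at least $k$ and
$\varphi(Z)=|\det(Z^*JZ)|^{1/k}$. Then
$\varphi(ZC^{1/2})=\varphi(Z)\det(C)^{1/k}$, so (S2) holds. By the polar
decomposition and AM--GM, the maximum in \eqref{eq:problem} is attained at an
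orthonormal frame when $n\ge k$. The case $J=I$ is the equally weighted
problem of \cite{Per}, with observations $L_i^*L_i$.

\subsection{Input, output, and guarantees}
The field, the score and the rational power $p$ are fixed. The input is the
list of rational matrices $L_i$. The output is a nonzero rational matrix $P$,
whose value is $kF(P)/\|P\|^2$. Randomized algorithms succeed with probability
at least $2/3$. For the algorithm we assume that $\varphi$ is semialgebraic
over $\mathbb Q$. The hardness results do not need this assumption, and all
reductions are deterministic.

\section{Sharp approximation guarantees}\label{sec:main}

\subsection{The computational threshold}
For a $d\times d$ matrix $\Sigma\succeq0$, let
$G_\Sigma\coloneqq k^{-1/2}\Sigma^{1/2}G$, where $G$ is a standard Gaussian
$d\times k$ matrix. Thus $\E G_\Sigma G_\Sigma^*=\Sigma$. Define the
\emph{Gaussian mean} and the \emph{envelope}
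\[
 g(\Sigma)\coloneqq\Mean_p[\varphi(G_\Sigma)],\qquad
 \widehat\varphi(\Sigma)\coloneqq
 \max\Bigl\{\sum_j\varphi(Z_j):\sum_jZ_jZ_j^*=\Sigma\Bigr\}.
\]
By Carath\'eodory's theorem, $d^2+1$ terms suffice, so the maximum exists. Put
\begin{equation}\label{eq:alpha}
 \alpha_\varphi(p)\coloneqq
 \inf\bigl\{g(\Sigma)/\widehat\varphi(\Sigma):
 \Sigma\succeq0,\ \widehat\varphi(\Sigma)>0\bigr\}.
\end{equation}

\begin{theorem}[Sharp classification]\label{thm:main}
Fix the field, a score $\varphi$, a rational $p\le1$, and $\eps>0$.
\begin{enumerate}
\item If $\varphi$ is semialgebraic over $\mathbb Q$, a randomized
polynomial-time algorithm finds a solution of \eqref{eq:problem} with value at
least $(\alpha_\varphi(p)-\eps)\OPT$.
\item Given an instance and a rational $v>0$, it is NP-hard to distinguish
$\OPT\ge v$ from $\OPT\le(\alpha_\varphi(p)+\eps)v$. In the first case, the
value $v$ is reached by an orthonormal frame.
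\end{enumerate}
\end{theorem}

In the second assertion we assume $\alpha_\varphi(p)+\eps<1$. The first
assertion is proved in Section~\ref{sec:round} and Appendix~\ref{app:alg}, and
the second in Section~\ref{sec:hard} and Appendix~\ref{app:hard}. For the
volume score with $d=k$, Minkowski's determinant inequality gives
$\widehat\varphi(\Sigma)=\det(\Sigma)^{1/k}$. Hence
$\alpha_\varphi(p)=\Mean_p[|\det G|^{2/k}/k]$, the Gamma product of
\cite{Per}. The theorem says nothing about $p>1$, a range that includes the
hypercontractive matrix norms.

\subsection{The matrix cube problem}
Let $R^\star$ be the supremum of the radii $R$ that satisfy \eqref{eq:cube}.
For independent standard Gaussians $\gamma_j\in\F$, define
\begin{equation}\label{eq:theta}
 \frac1{\vartheta_\F(d)}\coloneqq
 \min\Bigl\{\E\Bigl|\sum_{j=1}^d\lambda_j|\gamma_j|^2\Bigr|:
 \lambda\in\R^d,\ \sum_j|\lambda_j|=1\Bigr\}.
\end{equation}
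For even $d$ one has
$\vartheta_\R(d)=\sqrt\pi\,\Gamma(1+d/4)/\Gamma(1/2+d/4)$ \cite{HKMS}. Thus
$\vartheta_\R(2)=\pi/2$, $\vartheta_\R(4)=2$ and
$\vartheta_\R(d)\sim\sqrt{\pi d}/2$.

\begin{theorem}[Optimality of the matrix cube theorem]\label{thm:cube}
Fix the field, $d\ge2$ and $1\le\rho<\vartheta_\F(d)$. For rational
self-adjoint matrices $B_i$ of rank at most $d$, approximating $R^\star$
within the factor $\rho$ is NP-hard. The semidefinite relaxation of Ben-Tal
and Nemirovski achieves the factor $\vartheta_\F(d)$.
\end{theorem}

\begin{theorem}[Growing rank]\label{thm:growing}
Over either field, there is a reduction that takes a 3SAT instance of size $N$
and a power of two $d\ge2$, runs in time $N^{O(\log d)}$, and returns rational
symmetric matrices of rank at most $d$ such that
\[
 \text{satisfiable}\ \Longrightarrow\ R^\star\le1,\qquad
 \text{unsatisfiable}\ \Longrightarrow\ R^\star\ge\sqrt d/3 .
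\]
Hence approximating $R^\star$ within any constant is NP-hard. Unless
$\mathrm{NP}$ has quasi-polynomial-time algorithms, no polynomial-time
algorithm achieves the factor $2^{(\log L)^{1-\eps}}$ on inputs of length $L$,
for any fixed $\eps>0$.
\end{theorem}

Both proofs are in Section~\ref{sec:robust}. Table~\ref{tab:cases} compares
these thresholds with the known ones.

\begin{table}[t]
\centering\small
\caption{Some cases of the classification over $\R$.}\label{tab:cases}
\begin{tabular}{@{}lllll@{}}
\toprule
Problem & Score & Power & Threshold & Hardness\\
\midrule
Squared $2\to1$ norm & $z^2$ & $1/2$ & $2/\pi$ & \cite{BRS}\\
Common-subspace volume & $|\det Z|^{2/k}$ & $p\le1$ &
 $\Mean_p[|\det G|^{2/k}/k]$ & \cite{Per}\\
Matrix cube of rank $d$ & $|z^*Jz|$, worst $J$ & $1$ &
 $1/\vartheta_\R(d)$ & Theorem~\ref{thm:cube}\\
Uncertainty block $\mathcal K$ & $\max_{\Delta\in\mathcal K}z^*\Delta z$ &
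 $1$ & \eqref{eq:alpha} & Corollary~\ref{cor:blocks}\\
\bottomrule
\end{tabular}
\end{table}

\section{The envelope relaxation and Gaussian rounding}\label{sec:round}

The envelope is nonnegative, superadditive and homogeneous of degree one. It
is therefore concave and increasing in the semidefinite order. Also
$\widehat\varphi(ZZ^*)\ge\varphi(Z)$, and Jensen's inequality gives
$\alpha_\varphi(p)\le1$. Define
\[
 \widehat F(X)\coloneqq\Mean_p\bigl[\widehat\varphi(L_iXL_i^*)\bigr],\qquad
 S^\star\coloneqq\sup\{\widehat F(X):X\succeq0,\ \tr X=k\}.
\]
This is a concave maximization problem, and $S^\star\ge\OPT$.

\begin{lemma}[Gaussian rounding]\label{lem:round}
Write $\alpha=\alpha_\varphi(p)$. Let $0<2\eps<\alpha$, and let $X$ be
feasible with $\widehat F(X)\ge(1-\eps)S^\star>0$. If
$P\coloneqq k^{-1/2}X^{1/2}G$ for a standard Gaussian $n\times k$ matrix $G$,
then
\[
 \Pr\bigl\{kF(P)/\|P\|^2\ge(\alpha-2\eps)S^\star\bigr\}\ge\eps^2/3 .
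\]
\end{lemma}
\begin{proof}
The matrix $L_iP$ has the law of $G_{L_iXL_i^*}$. Exchanging the two power
means gives
\[
 \E F(P)\ge\Mean_p[F(P)]=\Mean_p\bigl[g(L_iXL_i^*)\bigr]
 \ge\alpha\widehat F(X)\ge(\alpha-\eps)S^\star .
\]
Put $T\coloneqq\|P\|^2/k$. Then $\E T=1$, $\E T^2\le3$ and
$F(P)\le S^\star T$. If $E$ is the event in the statement, Cauchy--Schwarz
gives
\[
 \E F(P)\le(\alpha-2\eps)S^\star+S^\star\E[T\mathbf1_E]
 \le\bigl(\alpha-2\eps+\sqrt{3\Pr E}\bigr)S^\star .
\]
Compare the two bounds.
\end{proof}

The algorithm solves the relaxation approximately, draws $O(\eps^{-2})$
samples, and returns the best one. Appendix~\ref{app:alg} gives the bit
complexity.

\section{Matching computational hardness}\label{sec:hard}

A vector $x\in\R^{M\times Q}$ consists of $M$ \emph{blocks}, each with $Q$
coordinates $x_{i\sigma}$. A \emph{labeling} is a map $s:[M]\to[Q]$. Its
indicator vector $e_s$ is one at the positions $(i,s(i))$ and zero elsewhere.
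Write $R_s$ for the coordinate projector onto these positions.

\begin{theorem}[Block-energy promise]\label{thm:promise}
There is a reduction that takes a 3SAT instance of size $N$ and a number
$0<\delta\le1/2$, and runs in time $N^{O(\log(1/\delta))}$. It returns the
rational orthogonal projector $\Pi$ onto a subspace
$\W\subseteq\R^{M\times Q}$, where $Q\le\delta^{-O(1)}$, with the following
properties.
\begin{enumerate}
\item If the instance is satisfiable, then $e_s\in\W$ for some labeling $s$.
\item If it is unsatisfiable, then $\|R_s\Pi\|_{\rm op}^2\le\delta$ for every
labeling $s$.
\end{enumerate}
\end{theorem}

In the second case, let the entries $x_{i\sigma}$ be real or complex vectors
or matrices, and suppose that each real component of $x$ lies in $\W$. Choose
a largest entry in every block and apply the bound to each component. This
gives
\begin{equation}\label{eq:energy}
 \sum_i\max_\sigma\|x_{i\sigma}\|^2\le\delta\sum_{i,\sigma}\|x_{i\sigma}\|^2 .
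\end{equation}
No blocks are excluded from this estimate.

The proof has three steps. A constant gap is obtained first. In a tensor
power, this gap implies that vectors with sparse blocks violate the
constraints substantially. Finally, a vector supported on a labeling is moved
toward the subspace by a polynomial that keeps its blocks sparse.

\subsection{A constant gap}
We use the following form of the PCP theorem \cite{Fei}. For some constant
$\gamma>0$, there is a polynomial-time reduction from 3SAT to formulas with
three distinct variables per clause and five occurrences per variable. It
preserves satisfiability. On unsatisfiable inputs, every assignment violates
at least a $\gamma$ fraction of the clauses. From now on, $N$ is the number of
clauses of this formula.

We also use a polynomial-time constructible expander on the vertex set $[N]$
\cite{Din}. Its degree is bounded by a constant, and its Laplacian has
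spectral gap at least a constant $\lambda_0>0$.

Identify the seven satisfying assignments of each clause with $[7]$. For a
label $\sigma$ of a clause that contains the variable $u$, let
$\sigma(u)\in\{\pm1\}$ be the value it assigns to $u$. Consider these linear
forms in $y\in\R^{N\times7}$:
\begin{align}
 &\sum_\sigma y_{i\sigma}-\sum_\sigma y_{j\sigma}
 &&\text{for each expander edge }\{i,j\},\label{eq:forma}\\
 &\sum_\sigma\sigma(u)y_{i\sigma}-\sum_\sigma\sigma(u)y_{j\sigma}
 &&\text{for each variable }u\text{ shared by clauses }i<j.\label{eq:formb}
\end{align}
Each clause takes part in a bounded number of forms. So there is an absolute
integer $C_0$ such that the sum of their squares equals $C_0\,y^*Hy$ with
$0\preceq H\preceq I$. Each block row of $H$ has at most $b_0$ nonzero blocks,
where $b_0$ is also absolute. A satisfying assignment gives a labeling $s$
with $He_s=0$.

\begin{lemma}\label{lem:base}
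There is an absolute constant $0<c<1$ such that, in the unsatisfiable case,
every $y\in\R^{N\times7}$ and every labeling $s$ satisfy
\[
 y^*Hy+\|y-R_sy\|^2\ge c\|y\|^2 .
\]
\end{lemma}
\begin{proof}
Write $|y|_H\coloneqq(y^*Hy)^{1/2}$. This is a seminorm bounded by $\|y\|$.
Give each variable the value that $s$ assigns to it in its first clause. Every
clause violated by this assignment disagrees, on one of its variables, with
the first clause of that variable. Hence at least $\gamma N$ of the forms
\eqref{eq:formb} take the value $\pm2$ at $e_s$, and
$|e_s|_H^2\ge(4\gamma/C_0)\|e_s\|^2$.

Let $f\coloneqq R_sy$. Write $f=ae_s+f'$, where $a$ is the average of the $N$
selected entries. The forms \eqref{eq:forma} give
$\lambda_0\|f'\|^2\le C_0|f|_H^2$. Moreover,
\[
 \|ae_s\|\le\sqrt{C_0/(4\gamma)}\,|ae_s|_H
 \le\sqrt{C_0/(4\gamma)}\,\bigl(|f|_H+\|f'\|\bigr).
\]
Thus $\|f\|\le C_1|f|_H$ for an absolute constant $C_1$. It follows that
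$\|y\|\le C_1|y|_H+(C_1+1)\|y-f\|$. Take $c\coloneqq1/(2(C_1+1)^2)$.
\end{proof}

\subsection{Entropy in a tensor power}
Identify $(\R^{N\times7})^{\otimes D}$ with $\R^{M\times Q}$, using block
indices $i\in[N]^D$ and labels $\sigma\in[7]^D$. Let $H_t$ act as $H$ on the
$t$th factor, and put
\[
 \mathcal H\coloneqq\frac1D\sum_{t=1}^DH_t,\qquad
 \W\coloneqq\ker\mathcal H=(\ker H)^{\otimes D}.
\]
The \emph{width} of a vector is the largest number of nonzero entries in one
of its blocks.

\begin{lemma}\label{lem:entropy}
In the unsatisfiable case, every vector $x$ of width at most $K$ satisfies
\[
 x^*\mathcal Hx\ge\Bigl(c-\frac{\log K}D\Bigr)\|x\|^2 .
\]
\end{lemma}
\begin{proof}
Assume $\|x\|=1$ and draw $(i,\sigma)$ with probability $x_{i\sigma}^2$. Fix
$t$. Fixing all indices outside the $t$th factor leaves a slice
$y\in\R^{N\times7}$. Apply Lemma~\ref{lem:base} to each slice, with the
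labeling that selects a largest entry in each of its blocks. The sum over
slices is
\[
 c\le x^*H_tx+\E\Bigl[1-\max_a\Pr\{\sigma_t=a\mid i,\sigma_{-t}\}\Bigr]
 \le x^*H_tx+\Ent(\sigma_t\mid i,\sigma_{-t}),
\]
where $\sigma_{-t}$ lists the other coordinates of $\sigma$. The last step
uses $1-\max_aq_a\le-\log\max_aq_a\le\Ent(q)$ for a probability vector $q$.
By the chain rule, and because conditioning reduces entropy,
\[
 \sum_t\Ent(\sigma_t\mid i,\sigma_{-t})\le\Ent(\sigma\mid i)\le\log K .
\]
Averaging over $t$ finishes the proof.
\end{proof}

Every entropy in this argument is conditioned on the block index. This is why
the distribution of energy among the blocks plays no role.

\subsection{The polynomial filter}
\begin{proof}[Proof of Theorem~\ref{thm:promise}]
Choose an absolute integer $b$ with $\log(7b_0e(b+1))\le bc/2$. Let $\ell$ be
the least positive integer with $(4/c)(1-c/4)^{2\ell}\le\delta$, and set
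$D\coloneqq b\ell$. Then $D=O(\log(1/\delta))$. The projector $\Pi$ is the
$D$th tensor power of the projector onto $\ker H$, which is found by Gaussian
elimination. This gives the bounds on time and on $Q=7^D$. In the satisfiable
case, $e_s^{\otimes D}\in\W$ is the indicator of a labeling.

Consider the unsatisfiable case. Let $f$ be a unit vector of width one, and
put
\[
 x\coloneqq(I-\mathcal H)^\ell f .
\]
A block of $H_tz$ depends on at most $b_0$ blocks of $z$, and $H_t$ changes
only the $t$th coordinate of a label. Therefore $H_t$ multiplies width by at
most $7b_0$. The operators $H_t$ commute, so $(I-\mathcal H)^\ell$ is a linear
combination of at most $\binom{D+\ell}\ell$ monomials of degree at most
$\ell$. The width of $x$ is thus at most
\[
 \binom{D+\ell}\ell(7b_0)^\ell\le\bigl(7b_0e(b+1)\bigr)^\ell\le e^{cD/2}.
\]
Lemma~\ref{lem:entropy} gives $x^*\mathcal Hx\ge(c/2)\|x\|^2$.

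On the other hand, $0\preceq\mathcal H\preceq I$. Splitting its spectrum at
$c/4$ gives
\[
 x^*\mathcal Hx\le(c/4)\|x\|^2+(1-c/4)^{2\ell}.
\]
Hence $\|x\|^2\le\delta$. Since $\Pi x=\Pi f$, we obtain
$\|\Pi f\|^2\le\delta$. This holds for all unit vectors in the range of $R_s$,
so $\|R_s\Pi\|_{\rm op}^2=\|\Pi R_s\|_{\rm op}^2\le\delta$.
\end{proof}

To obtain hardness for a score, take a random matrix $\xi$ whose mean score is
close to the envelope at a nearly worst covariance. Test a block by forming
$\sum_\sigma\xi_\sigma x_{i\sigma}$ with independent copies $\xi_\sigma$. A
labeling returns a single copy of $\xi$. By \eqref{eq:energy}, in the
unsatisfiable case almost all the energy lies in blocks where the sum is
nearly Gaussian. Appendix~\ref{app:hard} carries this out.

\section{Robust linear matrix inequalities}\label{sec:robust}

\subsection{Independent uncertainty blocks}
Let $\mathcal K$ be a fixed compact set of self-adjoint $d\times d$ matrices,
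semialgebraic over $\mathbb Q$. Assume that it contains zero and a matrix with
a positive eigenvalue. Then
$\varphi_{\mathcal K}(z)\coloneqq\max_{\Delta\in\mathcal K}z^*\Delta z$ is a
score with $k=1$. Consider the largest $R$ such that
\begin{equation}\label{eq:blocks}
 R\sum_{i=1}^mL_i^*\Delta_iL_i\preceq I
 \qquad\text{for all }\Delta_1,\ldots,\Delta_m\in\mathcal K .
\end{equation}

\begin{corollary}\label{cor:blocks}
The optimal radius in \eqref{eq:blocks} can be approximated in polynomial time
within every constant factor above $1/\alpha_{\varphi_{\mathcal K}}(1)$. Every
factor in $[1,1/\alpha_{\varphi_{\mathcal K}}(1))$ is NP-hard. This threshold
equals one only if $\varphi_{\mathcal K}$ is a quadratic form.
\end{corollary}
\begin{proof}
Write $\varphi=\varphi_{\mathcal K}$. The optimal radius is $1/(m\OPT)$ at
$p=1$. Lemma~\ref{lem:round} gives
$\alpha_\varphi(1)S^\star\le\OPT\le S^\star$, and $S^\star$ is approximated in
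Appendix~\ref{app:alg}. Hardness is Theorem~\ref{thm:main}.

Suppose $\alpha_\varphi(1)=1$, and let $Y$ be a supergradient of
$\widehat\varphi$ at $I$. Homogeneity gives $\varphi(z)\le z^*Yz$ and
$\widehat\varphi(I)=\tr Y$. Since $g(I)=\tr Y$, the continuous nonnegative
function $z^*Yz-\varphi(z)$ has Gaussian mean zero. It therefore vanishes.
\end{proof}

\subsection{Fixed rank}
\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Choose a rational $\lambda$ with $\sum_j|\lambda_j|=1$ for which the
expectation in \eqref{eq:theta} is less than $1/\rho$. Put
$J\coloneqq\diag(\lambda)$ and $\varphi(z)\coloneqq|z^*Jz|$. Decomposing $I$
along the coordinate vectors gives $\widehat\varphi(I)\ge1$. Hence
$\alpha_\varphi(1)\le g(I)<1/\rho$. An instance of \eqref{eq:problem} gives
matrices $B_i\coloneqq L_i^*JL_i/m$ of rank at most $d$, with
$R^\star=1/\OPT$. Now apply Theorem~\ref{thm:main}.

We recall the upper bound of \cite{BN,BNR}. Their relaxation computes the
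largest $\widehat R$ for which there are $Y_i\succeq\pm B_i$ with
$\widehat R\sum_iY_i\preceq I$. Clearly $\widehat R\le R^\star$. By duality,
$1/\widehat R=\sum_i\|X^{1/2}B_iX^{1/2}\|_1$ for some $X\succeq0$ of trace
one. If $x$ is Gaussian with covariance $X$, then $\E\|x\|^2=1$, and
\eqref{eq:theta} gives
$\E\sum_i|x^*B_ix|\ge1/(\vartheta_\F(d)\widehat R)$. Thus
$R^\star\le\vartheta_\F(d)\widehat R$.
\end{proof}

\subsection{Growing rank}
Here the central limit test is replaced by a second-moment computation with
limited independence, as in \cite{AMS}.

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
Apply Theorem~\ref{thm:promise} with $\delta=1/d$. Let $J$ be a $d\times d$
diagonal sign matrix of trace zero. Let
$(r_\sigma,h_\sigma)_{\sigma\in[Q]}$ be four-wise independent and uniform on
$\{\pm1\}\times[d]$. Polynomials of degree at most three over a field of
characteristic two realize them on a uniform sample space $\Omega$ of size
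$O((Q+d)^4)$.

For $\omega\in\Omega$, let $T_\omega:\F^Q\to\F^d$ send the $\sigma$th
coordinate vector to $r_\sigma$ times the $h_\sigma$th coordinate vector.
Define
\[
 L_{i\omega}x\coloneqq T_\omega(\Pi x)_i,\qquad
 B_{i\omega}\coloneqq L_{i\omega}^*JL_{i\omega}/|\Omega| .
\]
In the satisfiable case, the unit vector $x=e_s/\sqrt M$ has
$\sum_{i,\omega}|x^*B_{i\omega}x|=1$.

For any $y\in\F^Q$,
\[
 y^*T_\omega^*JT_\omega y=\sum_\sigma J_{h_\sigma h_\sigma}|y_\sigma|^2
 +2\sum_{\sigma<\tau}r_\sigma r_\tau\mathbf1_{\{h_\sigma=h_\tau\}}
 J_{h_\sigma h_\sigma}\re(\overline{y_\sigma}y_\tau).
\]
The summands are pairwise orthogonal in $L^2(\Omega)$. Hence the second moment
is at most $\sum_\sigma|y_\sigma|^4+(2/d)\|y\|^4$, and
\[
 \E_\omega|y^*T_\omega^*JT_\omega y|
 \le\|y\|\max_\sigma|y_\sigma|+\sqrt{2/d}\,\|y\|^2 .
\]
In the unsatisfiable case, sum this over the blocks of $\Pi x$, where
$\|x\|=1$. Cauchy--Schwarz and \eqref{eq:energy} bound the sum by
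$(1+\sqrt2)/\sqrt d<3/\sqrt d$.

For the last assertion, take $d=2^{\lceil\log N\rceil^a}$ with an integer
$a>1/\eps$. The reduction is quasi-polynomial, and
$\log L=O((\log N)^{a+1})$. Therefore $(\log L)^{1-\eps}=o(\log d)$.
\end{proof}

\section{Martin means of three subspaces}\label{sec:martin}

For orthonormal $k$-frames $U_1,\ldots,U_m$, the equally weighted Martin loss
of an orthonormal $k$-frame $P$ is
\[
 \mathcal L(P)\coloneqq-\frac1m\sum_{i=1}^m\log|\det(U_i^*P)|^2 .
\]
Peregudin \cite{Per} gives its minimizer for $m=2$ and proves hardness when
$m$ is unbounded. He leaves the case $m=3$ open.

\begin{theorem}[Three-view hardness]\label{thm:martin}
There is an absolute constant $C$ such that, over either field, the following
problem is NP-hard. Given $k$ and rational bases of three $k$-dimensional
subspaces of $\F^{3k}$, approximate $\min_P\mathcal L(P)$ within additive
error $k^{-C}$.
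\end{theorem}

The proof, in Appendix~\ref{app:martin}, is independent of
Section~\ref{sec:hard}. For nearly orthogonal subspaces, the Martin problem is
to first order a Procrustes problem with three unitary blocks. The
second-order expansion of the trace norm then encodes \textsc{Max-Cut}. We do
not determine the optimal approximation factor for a fixed number of subspaces.

\appendix

\section{Algorithms and numerical precision}\label{app:alg}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We may assume that $2\eps<\alpha_\varphi(p)$. Below, $B$ denotes a quantity
bounded by a polynomial in the input length.

\emph{Evaluation.}
The envelope is a maximum over a fixed number of terms. By quantifier
elimination it is a fixed semialgebraic function over $\mathbb Q$ \cite{BPR}.
At a rational argument, $\varphi$ and $\widehat\varphi$ therefore take
algebraic values of bounded degree and polynomial bit size. These values can
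be tested for zero and computed to any number of bits in polynomial time. The
nonzero ones lie in $[2^{-B},2^B]$. So $F$ and $\widehat F$ can be evaluated
to any relative accuracy.

\emph{Optimization.}
Every feasible $X$ satisfies $X\preceq kI$. Hence
$\widehat F(kI/n)\le S^\star\le n\widehat F(kI/n)$. Either $S^\star=0$ and
every output is optimal, or $2^{-B}\le S^\star\le2^B$. In the affine space
$\tr X=k$, consider the convex body
$\{(X,t):X\succeq0,\ -1\le t\le\widehat F(X)\}$. It has a weak membership
oracle and contains a ball of radius $1/(2n)$ around $(kI/n,-1/2)$. Weak
optimization \cite[Section~4.3]{GLS}, followed by a small move toward this
center, gives a rational $X\succ0$ as required in Lemma~\ref{lem:round}.

\emph{Sampling.}
Draw $O(\eps^{-2})$ samples. With probability at least $9/10$, one of them
succeeds and all have norm in $[2^{-B},2^B]$. A continuous semialgebraic
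function is H\"older continuous on a ball. So polynomially many bits of a
sample determine each of its scores within any prescribed exponentially small
error. For $p>0$, this determines $F$ to the required accuracy, because
$|a^p-b^p|\le|a-b|^p$. For $p\le0$, the $m$ scores of a successful sample are
at most $2^B$ and have geometric mean at least $2^{-B}$. Each is then at least
$2^{-2mB}$, so the errors can be made relative. Return the best rational
approximation of a sample, and rescale $\eps$.
\end{proof}

\section{Hardness for an arbitrary score}\label{app:hard}

Write $\alpha=\alpha_\varphi(p)$, and fix $c_\varphi$ with
$\varphi(Z)\le c_\varphi\|Z\|^2$.

\subsection{Semicontinuity and a finite test distribution}

\begin{lemma}\label{lem:usc}
If $Z_n\to Z$ in distribution and $\E\|Z_n\|^2\to\E\|Z\|^2<\infty$, then
$\limsup_n\Mean_p[\varphi(Z_n)]\le\Mean_p[\varphi(Z)]$. In particular, $g$ is
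upper semicontinuous.
\end{lemma}
\begin{proof}
The variables $\|Z_n\|^2$ are uniformly integrable. For $t>0$, the functions
$(\varphi+t)^p$ and $\log(\varphi+t)$ are continuous and have at most
quadratic growth in absolute value. Hence
$\Mean_p[\varphi(Z_n)+t]\to\Mean_p[\varphi(Z)+t]$. Let $t\downarrow0$ and use
monotone convergence.
\end{proof}

\begin{lemma}\label{lem:gadget}
For every $\alpha'>\alpha$ there is a random matrix $\xi$, uniform on a finite
multiset of rational $d\times k$ matrices, with the following properties. With
$\Sigma\coloneqq\E\xi\xi^*$,
\[
 g(\Sigma)<\alpha'\Mean_p[\varphi(\xi)],
\]
and $\xi$ has the same first and second moments as $G_\Sigma$, both regarded
as real random vectors.
\end{lemma}
\begin{proof}
By \eqref{eq:alpha}, there are finitely many matrices $Z_j$ with
\begin{equation}\label{eq:strict}
 g\Bigl(\sum_jZ_jZ_j^*\Bigr)<\alpha'\sum_j\varphi(Z_j).
\end{equation}
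If $p\le0$, we can also arrange that every $\varphi(Z_j)$ is positive. When
$\{\varphi>0\}$ is dense, perturb the $Z_j$; Lemma~\ref{lem:usc} preserves
\eqref{eq:strict}. Otherwise $\varphi$ vanishes on a nonempty open set. Choose
the $Z_j$ in the open set $\{\varphi>0\}$ with $\sum_jZ_jZ_j^*\succ0$. The
left side of \eqref{eq:strict} is then zero.

Let $\xi$ equal $Z_j/\sqrt{\pi_j}$ with probability $\pi_j$, where $\pi_j$ is
proportional to $\varphi(Z_j)+t$. Then $\E\xi\xi^*=\sum_jZ_jZ_j^*$, and
$\Mean_p[\varphi(\xi)]\to\sum_j\varphi(Z_j)$ as $t\downarrow0$. So the
required strict inequality holds for small $t$. By continuity and
Lemma~\ref{lem:usc}, it survives when the atoms and probabilities are replaced
by nearby rational ones.

Finally, multiply $\xi$ on the right by an independent uniform monomial matrix
whose nonzero entries are signs over $\R$ and fourth roots of unity over $\C$.
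This changes neither $\varphi(\xi)$ nor $\xi\xi^*$. It gives $\E\xi=0$ and
$\E\xi_{ab}\overline{\xi_{a'b'}}=\Sigma_{aa'}\delta_{bb'}/k$. Over $\C$ it
also gives $\E\xi_{ab}\xi_{a'b'}=0$.
\end{proof}

\subsection{Gaussian comparison}

\begin{lemma}\label{lem:clt}
Let $\xi_\sigma$ be independent copies of this $\xi$, and let $\eta>0$. There
is $\tau>0$ with the following property. If finitely many matrices
$Y_\sigma\in\F^{k\times k}$ satisfy $\sum_\sigma\|Y_\sigma\|^2=k$ and
$\max_\sigma\|Y_\sigma\|^2\le\tau k$, then
\[
 \Mean_p\Bigl[\varphi\Bigl(\sum_\sigma\xi_\sigma Y_\sigma\Bigr)\Bigr]
 \le g(\Sigma)+\eta .
\]
\end{lemma}
\begin{proof}
Otherwise, take counterexamples with $\tau\to0$. Along a subsequence,
$\sum_\sigma Y_\sigma^*Y_\sigma$ tends to some $C\succeq0$ of trace $k$. The
summands are independent, centered and uniformly small. By the Lindeberg
central limit theorem, the sums converge in distribution to $G_\Sigma C^{1/2}$.
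All of these random matrices have expected squared norm $\tr\Sigma$. So
Lemma~\ref{lem:usc} bounds the upper limit of the means by
$h(C)\coloneqq\Mean_p[\varphi(G_\Sigma C^{1/2})]$.

The function $h$ is concave by (S2). It is invariant under orthogonal or
unitary conjugation, by (S1) and Gaussian invariance. Averaging $C$ over the
cyclic permutations of an eigenbasis gives $h(C)\le h(I)=g(\Sigma)$. This is a
contradiction.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
\emph{Parameters.}
Take $\xi$ from Lemma~\ref{lem:gadget} with $\alpha'=\alpha+\eps$, and let
$\Xi$ be its multiset of values. Choose a rational
$0<v_0\le\Mean_p[\varphi(\xi)]$ and $\eta>0$ with
$g(\Sigma)+2\eta\le\alpha'v_0$. Obtain $\tau$ from Lemma~\ref{lem:clt}. Then
choose $\delta\le1/2$ with $c_\varphi(\tr\Sigma)\delta/\tau\le\eta$, and apply
Theorem~\ref{thm:promise}. The block length $Q$ is a constant.

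\emph{Construction.}
Let $n\coloneqq MQk$. For $P\in\F^{n\times k}$, split $(\Pi\otimes I_k)P$ into
$k\times k$ matrices $Y_{i\sigma}$. For each $i\in[M]$ and each
$\boldsymbol\xi=(\xi_1,\ldots,\xi_Q)\in\Xi^Q$, include the rational matrix
defined by
\[
 L_{i,\boldsymbol\xi}P\coloneqq\sum_\sigma\xi_\sigma Y_{i\sigma}.
\]
The instance has polynomial size. Set $v\coloneqq v_0/M$.

\emph{Completeness.}
If $e_s\in\W$, then $P\coloneqq M^{-1/2}e_s\otimes I_k$ is an orthonormal
frame, and $L_{i,\boldsymbol\xi}P=\xi_{s(i)}/\sqrt M$. Hence $F(P)\ge v$.

\emph{Soundness.}
Let $\|P\|^2=k$ and put $w_i\coloneqq\sum_\sigma\|Y_{i\sigma}\|^2/k$. Then
$\sum_iw_i\le1$. Let $\mu_i$ be the power mean of
$\varphi(L_{i,\boldsymbol\xi}P)$ over $\boldsymbol\xi$. Call block $i$
\emph{spread} if $\max_\sigma\|Y_{i\sigma}\|^2\le\tau kw_i$. For a spread
block, Lemma~\ref{lem:clt} and homogeneity give
$\mu_i\le(g(\Sigma)+\eta)w_i$. For every block,
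\[
 \mu_i\le c_\varphi\,\E\|L_{i,\boldsymbol\xi}P\|^2=c_\varphi(\tr\Sigma)w_i .
\]
By \eqref{eq:energy}, the weights $w_i$ of the blocks that are not spread sum
to at most $\delta/\tau$. Therefore
\[
 F(P)=\Mean_p[\mu_i]\le\frac1M\sum_i\mu_i
 \le\frac{g(\Sigma)+2\eta}M\le(\alpha+\eps)v .\qedhere
\]
\end{proof}

\section{Three-view hardness}\label{app:martin}

We prove Theorem~\ref{thm:martin}. Take a graph on $[N]$ whose maximum cut has
size $c^\star$. Over $\R$, let $r=2$ and
$J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Over $\C$, let
$r=1$ and $J=\sqrt{-1}$. In both cases, every skew-adjoint $r\times r$ matrix
is a real multiple of $J$.

Put $k\coloneqq rN$ and let $\mathcal U$ be the orthogonal or unitary group of
order $k$. Matrices of order $k$ are split into $r\times r$ blocks indexed by
$a,b\in[N]$. We write $O^*(t)$ for a quantity of norm at most $k^{O(1)}t$.
The parameters $\eta,\nu,\zeta$ are small inverse powers of $k$, chosen in
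this order.

\subsection{From cuts to one unitary matrix}
Write $U\in\mathcal U$ as $S+K$, with $S$ self-adjoint and $K$ skew-adjoint.
Then $S^2-K^2=I$, so $\sum_b(\|S_{ab}\|^2+\|K_{ab}\|^2)=r$ for every $a$. Put
\[
 q(U)\coloneqq\sum_{a,b}\frac{\|K_{ab}\|^2}{a+b},\qquad
 \kappa_{ab}\coloneqq\frac1{4a}+\frac1{4b}-\frac1{a+b}
 =\frac{(a-b)^2}{4ab(a+b)} .
\]
With $q_0\coloneqq\sum_ar/(2a)$, we obtain
\begin{equation}\label{eq:q}
 q(U)=q_0-\sum_{a,b}\frac{\|S_{ab}\|^2}{2a}
 -2\sum_{a<b}\kappa_{ab}\|K_{ab}\|^2 .
\end{equation}
For each edge choose a rational $t_{ab}$ with
$|t_{ab}^2/\kappa_{ab}-1|\le\eta$, and put $t_{ab}\coloneqq0$ for other pairs.
Define the real-linear function
$l(U)\coloneqq4\eta\sum_{a<b}t_{ab}\re\tr K_{ab}$. We claim that
\begin{equation}\label{eq:step1}
 \max_{\mathcal U}(q+l)=q_0+2r\eta^2c^\star+O^*(\eta^3).
\end{equation}
The terms of $q+l$ that involve $K_{ab}$, for $a<b$, are
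\begin{equation}\label{eq:pair}
 -2\kappa_{ab}\|K_{ab}\|^2+4\eta t_{ab}\re\tr K_{ab}
 \le2r\eta^2t_{ab}^2/\kappa_{ab},
\end{equation}
with equality at $K_{ab}=(\eta t_{ab}/\kappa_{ab})I$.

\emph{Upper bound.}
The matrix $\diag(J,\ldots,J)$ has value $q_0$. So \eqref{eq:q} shows that, at
a maximizer, $S$ and all off-diagonal blocks of $K$ are $O^*(\eta)$. The
diagonal blocks of $K^2=S^2-I$ now give $K_{aa}=s_aJ+O^*(\eta^2)$ for some
signs $s_a$. Its off-diagonal blocks give
\[
 s_aJK_{ab}+s_bK_{ab}J=O^*(\eta^2).
\]
If $s_a=s_b$, multiply by $J^{-1}$ and take the trace to get
$\tr K_{ab}=O^*(\eta^2)$. The left side of \eqref{eq:pair} is then at most
$O^*(\eta^3)$. For the pairs with $s_a\ne s_b$, use \eqref{eq:pair}.

\emph{Lower bound.}
Let the signs $s_a$ describe a maximum cut, and put
$J_s\coloneqq\diag(s_aJ)$. Let $E$ be skew-adjoint, with
$E_{ab}=(\eta t_{ab}/\kappa_{ab})I$ when $a<b$ and $s_a\ne s_b$, and with zero
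blocks when $s_a=s_b$. Then $E$ anticommutes with $J_s$. Hence
$U\coloneqq(J_s+E)(I-E^2)^{-1/2}$ is skew-adjoint and belongs to $\mathcal U$.
It equals $J_s+E+O^*(\eta^2)$. Substitution in \eqref{eq:q} and
\eqref{eq:pair} proves \eqref{eq:step1}.

\subsection{From one matrix to three blocks}
Let $T\coloneqq\diag(aI_r)_{a\in[N]}$. The trace norm is analytic within
operator distance $1/2$ of $T$, and its third derivative there is $O^*(1)$.
Its Taylor expansion is
\[
 \max_{V\in\mathcal U}\re\tr\bigl(V^*(T+\nu U)\bigr)=\|T+\nu U\|_1
 =\tr T+\nu\re\tr U+\nu^2q(U)+O^*(\nu^3).
\]
To identify the quadratic term, put $V=e^{\nu X}$ with $X$ skew-adjoint. The
coefficient of $\nu^2$ is
$\re\tr(X^*K)-\frac14\sum_{a,b}(a+b)\|X_{ab}\|^2$, whose maximum is $q(U)$.

Now consider
\[
 \re\tr\bigl(V^*(T+\nu U)\bigr)-\nu\re\tr U+\nu^2l(U).
\]
Substitute $U=Z_2Z_1^*$ and $V=Z_3Z_1^*$, with $Z_i\in\mathcal U$, and stack
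the $Z_i$ into a $3k\times k$ matrix $Z$. Since $\tr(V^*U)=\tr(Z_3^*Z_2)$, the
expression equals $\tr(Z^*AZ)$ for a rational self-adjoint matrix $A=O^*(1)$.
Therefore
\begin{equation}\label{eq:step2}
 \mu\coloneqq\max_{Z\in\mathcal U^3}\tr(Z^*AZ)
 =\tr T+\nu^2\max_{\mathcal U}(q+l)+O^*(\nu^3).
\end{equation}

\subsection{From three blocks to three subspaces}
Let $V_1,V_2,V_3$ be the $3k\times k$ block columns of $I+\zeta A$. Their
ranges are the three input subspaces. For an orthonormal frame $P$, put
$Z\coloneqq\sqrt3\,P$ and $W\coloneqq(I+\zeta A)Z$. The blocks of $W$ are
$W_i=V_i^*Z$. Hence
\[
 \mathcal L(P)=c_0-\tfrac13\Lambda(Z),\qquad
 \Lambda(Z)\coloneqq\sum_{i=1}^3\log|\det W_i|^2,
\]
where $c_0\coloneqq k\log3+\frac13\sum_i\log\det(V_i^*V_i)$ does not depend on
$P$.

Apply $\log s^2\le s^2-1-(s-1)^2$ to the singular values of the three blocks.
If $\omega$ is the Frobenius distance from $W$ to $\mathcal U^3$, this gives
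\[
 \Lambda(Z)\le\|W\|^2-3k-\omega^2=2\zeta\tr(Z^*AZ)+O^*(\zeta^2)-\omega^2 .
\]
The matrix $Z$ is within $\omega+O^*(\zeta)$ of $\mathcal U^3$. So
$\tr(Z^*AZ)\le\mu+O^*(\omega+\zeta)$, and maximizing over $\omega$ gives
$\Lambda(Z)\le2\zeta\mu+O^*(\zeta^2)$.

Conversely, if $Z\in\mathcal U^3$, then $Z/\sqrt3$ is an orthonormal frame,
and
\[
 \Lambda(Z)=\sum_i\log\bigl|\det\bigl(I+\zeta Z_i^*(AZ)_i\bigr)\bigr|^2
 =2\zeta\tr(Z^*AZ)+O^*(\zeta^2).
\]
Thus $\max\Lambda=2\zeta\mu+O^*(\zeta^2)$. Combining this with
\eqref{eq:step1} and \eqref{eq:step2} yields
\[
 \min_P\mathcal L(P)=c_1-\tfrac43r\zeta\nu^2\eta^2
 \Bigl[c^\star+O^*\Bigl(\eta+\frac\nu{\eta^2}
 +\frac\zeta{\nu^2\eta^2}\Bigr)\Bigr],
\]
where $c_1$ can be computed to any precision in polynomial time. Choose
$\eta$, then $\nu$, then $\zeta$ so that the error in the bracket is below
$1/8$. An estimate of the minimum within $\zeta\nu^2\eta^2/8$ then determines
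the integer $c^\star$. This proves Theorem~\ref{thm:martin}.\qed

\begin{thebibliography}{99}\small

\bibitem{AMS} N. Alon, Y. Matias, M. Szegedy. The space complexity of
approximating the frequency moments. \emph{J. Comput. Syst. Sci.} 58 (1999).

\bibitem{Bar} A. Barvinok. Convexity of the image of a quadratic map via the
relative entropy distance. \emph{Beitr. Algebra Geom.} 55 (2014).

\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy. \emph{Algorithms in Real
Algebraic Geometry}, 2nd ed. Springer, 2006.

\bibitem{BEN} A. Ben-Tal, L. El Ghaoui, A. Nemirovski. \emph{Robust
Optimization}. Princeton University Press, 2009.

\bibitem{BN} A. Ben-Tal, A. Nemirovski. On tractable approximations of
uncertain linear matrix inequalities affected by interval uncertainty.
\emph{SIAM J. Optim.} 12 (2002).

\bibitem{BNR} A. Ben-Tal, A. Nemirovski, C. Roos. Extended matrix cube
theorems with applications to $\mu$-theory in control. \emph{Math. Oper. Res.}
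28 (2003).

\bibitem{BGGLT} V. Bhattiprolu, M. K. Ghosh, V. Guruswami, E. Lee,
M. Tulsiani. Inapproximability of matrix $p\to q$ norms. \emph{SIAM J.
Comput.} 52 (2023).

\bibitem{BRS} J. Bri\"et, O. Regev, R. Saket. Tight hardness of the
non-commutative Grothendieck problem. \emph{Theory Comput.} 13 (2017).

\bibitem{Din} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54
(2007).

\bibitem{DS} I. Dinur, D. Steurer. Analytical approach to parallel repetition.
\emph{STOC} 2014.

\bibitem{ENO} F. Ebrahimnejad, A. Nagda, S. Oveis Gharan. On approximability
of the permanent of PSD matrices. Preprint, 2024.

\bibitem{EH} L. Eldar, A. W. Harrow. Local Hamiltonians whose ground states
are hard to approximate. \emph{FOCS} 2017.

\bibitem{Fei} U. Feige. A threshold of $\ln n$ for approximating set cover.
\emph{J. ACM} 45 (1998).

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric
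Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{GRSW} V. Guruswami, P. Raghavendra, R. Saket, Y. Wu. Bypassing UGC
from some optimal geometric inapproximability results. \emph{ACM Trans.
Algorithms} 12 (2016).

\bibitem{HKMS} J. W. Helton, I. Klep, S. McCullough, M. Schweighofer.
Dilations, linear matrix inequalities, the matrix cube problem and beta
distributions. \emph{Mem. Amer. Math. Soc.} 257 (2019).

\bibitem{KTT} K. Kellner, T. Theobald, C. Trabandt. Containment problems for
polytopes and spectrahedra. \emph{SIAM J. Optim.} 23 (2013).

\bibitem{Nem} A. Nemirovskii. Several NP-hard problems arising in robust
stability analysis. \emph{Math. Control Signals Systems} 6 (1993).

\bibitem{Nes} Yu. Nesterov. Semidefinite relaxation and nonconvex quadratic
optimization. \emph{Optim. Methods Softw.} 9 (1998).

\bibitem{UG} OpenAI. The Unique Games Theorem. Preprint, September 2026.

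\bibitem{Per} A. Peregudin. Sharp approximation thresholds for power means of
common-subspace volumes. arXiv:2610.39148, 2026.

\bibitem{Rag} P. Raghavendra. Optimal algorithms and inapproximability results
for every CSP? \emph{STOC} 2008.

\end{thebibliography}
\end{document}
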